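\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}

\begin{document}

\title{The Ricci flow with conical initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact space with conical singularities, at points or along closed submanifolds, is the initial value of a smooth Ricci flow whenever its cones are asymptotic cones of expanding solitons and the metric approaches its conical model at a H\"older rate. The solitons can be prescribed, and no curvature or stability condition is imposed on them. As a corollary, in every dimension $n\ge5$ there is a Ricci flow on a closed manifold which has continuations of different topology past its first singular time. The proof rests on a Schauder-type estimate, in time weighted H\"older spaces, for a right inverse of the linearized flow.
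\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1982, Hamilton \cite{Ha} introduced the Ricci flow
\begin{equation}
\frac{\partial g}{\partial t}=-2\Ric(g).
\end{equation}
On a closed manifold it has a short time solution for every smooth initial metric, but the solution may become singular. In dimension three, Kleiner--Lott \cite{KL} constructed a flow through singularities and Bamler--Kleiner \cite{BK} proved that it is unique. In higher dimensions a flow can also pinch to a cone. Feldman--Ilmanen--Knopf \cite{FIK} found noncompact examples in which a shrinking soliton converges to a cone and an expanding soliton carries the flow on. To use such models on closed manifolds, one has to solve the following problem.

\begin{prob}\label{prob1}
Given a compact space with conical singularities and an expanding soliton asymptotic to each of its cones, is there a Ricci flow which starts from this space and is modelled on these solitons?
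\end{prob}

Gianniotis--Schulze \cite{GS} solved it for isolated singularities whose cones have nonnegative curvature operator, using Deruelle's expanders \cite{De} and their stability \cite{DL}. Lavoyer \cite{La} treated positively curved cones along a closed curve. For K\"ahler expanders see \cite{CHL}, and for uniqueness from singular data see \cite{FLS}. The constructions of \cite{GS,La} depend on the stability of the soliton. Stability is not provided by the degree theory with which Bamler--Chen \cite{BC} produced expanders in dimension four. Nor should it be expected when one cone has many expanders. Angenent--Knopf \cite{AK} found such cones, and showed with them that a complete \emph{noncompact} flow can have several continuations. Stolarski \cite{St} showed that every asymptotically conical shrinker models a singularity of a closed flow. This leaves a second problem.

\begin{prob}\label{prob2}
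Can a Ricci flow on a closed manifold have more than one continuation through a singularity?
\end{prob}

To our knowledge both problems have remained open. We answer the first under a H\"older rate assumption, and the second in all dimensions $n\geq5$. The terms in the main theorem are defined in Section \ref{sec2.2}.

\begin{thm}[Theorem \ref{exist} and Theorem \ref{smooth}]\label{main}
Let $(Z,g_0)$ be a conical space with regular part $Z^\circ$, and choose a compatible expander $N$ for each component of its singular set. Assume that either
\begin{enumerate}
\item[i)] $g_0$ approaches its conical model at a H\"older rate, or
\item[ii)] the expanders are nondegenerate.
\end{enumerate}
Let $M\supset Z^\circ$ be the closed manifold obtained by replacing the cones with the expanders. Then there is a smooth Ricci flow $g(t)$, $0<t\le T$, on $M$ with the following properties.
\begin{enumerate}
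\item[a)] $t|\Rm|$ is bounded, and $(M,g(t))\to Z$ in the Gromov--Hausdorff sense as $t\to0$.
\item[b)] There are diffeomorphisms $\Phi_t$ of $M$ such that $(\Phi_t)_*g(t)\to g_0$ locally uniformly on $Z^\circ$. If $g_0$ is smooth on $Z^\circ$, there is an open embedding $\Psi:Z^\circ\to M$ such that $\Psi^*g(t)$ extends smoothly to $t=0$ with value $g_0$.
\item[c)] Along a $k$-dimensional component of the singular set, the parabolic blow-ups at $t=0$ converge smoothly to the expander $N\times\bR^k$.
\end{enumerate}
\end{thm}

\begin{rmk}
In case i) the expanders may be unstable and degenerate. Case ii) needs no rate and also allows instability. It applies to the expanders of \cite{GS,La}, which are strictly stable. We assume that the cone is constant along each component of the singular set.
\end{rmk}

By \cite{BC}, every cone over $\bS^3$ with nonnegative scalar curvature is the asymptotic cone of an expander on $\bR^4$. Therefore we have the following.

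\begin{cor}
Let $Z$ be a four-dimensional conical space with isolated singularities, modelled at a H\"older rate on cones over $\bS^3$ of nonnegative scalar curvature. Then a smooth Ricci flow on a closed manifold starts from $Z$.
\end{cor}

Our starting point is the method of He--Zeng \cite{HZ} for the Calabi flow with rough initial data; see \cite{Si,KoL} for earlier work on rough data. They write the solution as a smoothing of the data plus a correction, and find the correction by a contraction in parabolic H\"older spaces whose time weights are dictated by scaling. Their key observation is that for short time the constant in the linear estimate does not depend on the reference metric. One may therefore fix the size of a neighborhood first, and afterwards choose a reference metric that close to the data. We follow this scheme with reference metrics that are exactly conical near the singular set.

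The new difficulty is that the linearized operator has a potential of size $1/t$, so the initial value problem is ill posed in the weighted spaces. But a contraction only needs a \emph{right inverse}. We construct one from the map which evolves a tensor on the soliton from time $1$ to time $2$. Its finitely many growing modes are solved backward in time. This is the Lyapunov--Perron method; related ideas for self-similar Navier--Stokes flows appear in \cite{JS,ABC}. Along an edge each growing mode satisfies a heat equation, which cannot be solved backward. There we send backward only the frequencies below $t^{-1/2}$, and let diffusion remove the others.

The same argument produces closed flows which run into a conical singularity, with a H\"older rate at the final time (Theorem \ref{shrink}). By a \emph{continuation} of a flow that converges to $(Z,g_0)$ as $t\to0^-$, we mean a flow on a closed manifold with properties a) and b). The two flows then join to a smooth Ricci flow on $Z^\circ$. As an application, we solve Problem \ref{prob2}.

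\begin{thm}\label{nonunique}
Let $p,q\ge2$, $p+q\le8$ and $J\ge1$. There is a smooth Ricci flow on $\bS^p\times\bS^{q+1}$, $-T\le t<0$, which forms Type I singularities at two points and is smooth up to $t=0$ elsewhere. It has $J$ pairwise nonisometric continuations on $\bS^p\times\bS^{q+1}$, and $J$ more on $\bS^{p+q+1}$. Consequently, in every dimension $n\ge5$ there is a closed Ricci flow with continuations on nonhomeomorphic manifolds.
\end{thm}

Section \ref{sec2} fixes the notation and builds an approximate flow. Section \ref{sec3} treats the linear equation. Section \ref{sec4} contains the fixed point argument. In Section \ref{sec5} we study the behavior at $t=0$ and prove Theorem \ref{nonunique}.

\section{Preliminaries}\label{sec2}

\subsection{Notations}
Fix $\alpha\in(0,1)$ and a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. A family of metrics is \emph{controlled at scale $\ell$} if, after parabolic rescaling by $\ell(z)^{-2}$ about any point $z$, there is a chart of definite size in which it is uniformly equivalent to the Euclidean metric and all its space and time derivatives are bounded.

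Constants $C,c$ depend only on the local models below and on the exponents. Constants $C_*,T_*$ may also depend on the reference metric and the initial metric. The symbol $o(1)$ tends to zero with $T$ when these are fixed.

\subsection{Solitons and conical spaces}\label{sec2.2}
A \emph{cone} is $\cC=(0,\infty)\times\Sigma$ with $g_\cC=dr^2+r^2g_\Sigma$, where $\Sigma$ is closed, connected and of positive dimension. Asymptotically conical solitons are always understood in the smooth sense, and we describe them by their self-similar flows.

\begin{defn}
An \emph{expander} (resp.\ \emph{shrinker}) asymptotic to $\cC$ is a Ricci flow $e(t)$, $t>0$ (resp.\ $t<0$), on a connected manifold $N$ containing $\cC$ as an open set, such that
\begin{enumerate}
\item[i)] the dilations of $\cC$ extend to a smooth action $D_\lambda$ of $(0,\infty)$ on $N$, with $D_\lambda^*e(\lambda^2t)=\lambda^2e(t)$;
\item[ii)] $r$, extended by zero, is continuous and proper on $N$;
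\item[iii)] on $\cC$ the flow extends smoothly to $t=0$, with $e(0)=g_\cC$.
\end{enumerate}
\end{defn}

Put $\rho=|t|^{1/2}\vartheta(r|t|^{-1/2})$, where $\vartheta$ is smooth and nondecreasing, $\vartheta=1$ on $[0,\frac12]$, and $\vartheta(s)=s$ for $s\ge2$. By scaling and compactness, $e(t)$ is controlled at scale $\rho$, and
\begin{equation}\label{rho}
\rho\ge|t|^{1/2},\qquad |\nabla\rho|\le C,\qquad |\partial_t\rho|+|\nabla^2\rho|\le C\rho^{-1}.
\end{equation}
Write $\cL=\partial_t-\Delta_L$, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric $2$-tensors. An expander is \emph{nondegenerate} if $\cL u=0$ has no nonzero solution on $N\times(0,\infty)$ for which $(\rho^2/t)^\mu|u|$ is bounded for some $\mu>0$.

An \emph{edge model} consists of a cone $\cC$, a closed connected Riemannian manifold $(B,g_B)$ of dimension $k\ge0$, a compact Lie group $G$ acting isometrically on $\Sigma$, and a principal $G$-bundle $P\to B$ with a connection. For a $G$-invariant metric $g_F$ on a manifold $F$, let $g_B\oplus g_F$ be the submersion metric on $P\times_GF$ defined by the connection. A soliton is \emph{compatible} if the action of $G$ extends to $N$, preserves every $e(t)$ and commutes with $D_\lambda$. An isolated singularity is the case where $B$ is a point and $G$ is trivial; then every soliton is compatible.

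\begin{defn}
Let $Z^\circ$ be a connected manifold which is the union of a compact set and finitely many ends, each identified with $\{0<r\le1\}\subset P\times_G\cC$ for some edge model. Let $g_0$ be a locally $C^\beta$ metric on $Z^\circ$, $0<\beta<1$. Denote by $\omega(s)$ the $C^\beta$ norm of $g_0-g_B\oplus g_\cC$ on $\{s/2\le r\le s\}$, after all metrics are multiplied by $s^{-2}$. The completion $(Z,g_0)$ is a \emph{conical space} if $\omega(s)\to0$ as $s\to0$. The \emph{rate is H\"older} if $\omega(s)=O(s^\theta)$ for some $\theta\in(0,1]$.
\end{defn}

Replacing each end by $\{r\le1\}\subset P\times_GN$ gives a closed manifold $M\supset Z^\circ$. We set $r=1$ off the ends.

\subsection{The approximate flow}
A \emph{reference metric} is a smooth metric $g_*$ on $Z^\circ$ which equals $g_B\oplus g_\cC$ on $\{r\le2r_0\}$ for some small $r_0>0$. Every conical $g_0$ is a uniform limit of reference metrics. We consider two cases together. In the \emph{expanding case} all solitons are expanders and $I=(0,T]$. In the \emph{shrinking case} all are shrinkers, the singularities are isolated, and $I=[-T,0)$. On $M\times I$, for $T$ small, set
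\[
\tilde g(t)=\chi(r/r_0)\,\big(g_B\oplus e(t)\big)+\big(1-\chi(r/r_0)\big)\big(g_*-2t\Ric(g_*)\big),
\]
and let $\cE=\partial_t\tilde g+2\Ric(\tilde g)$. We modify $\rho$ on $\{r\ge r_0/2\}$, independently of $t$, so that $\rho=r_0$ for $r\ge r_0$ and \eqref{rho} still holds.

Choose normal coordinates $x$ about a point of $B$ and a gauge in which the connection form vanishes at $x=0$. The Killing fields of $G$ commute with $D_\lambda$, so their $j$-th derivatives are $O(\rho^{1-j})$. Comparing with the \emph{model} $dx^2+e(t)$ on $\bR^k\times N$, we get, for $|x|$ small and $r\le r_0$,
\begin{equation}\label{close}
\rho^{j+2l}\big|\nabla^j\partial_t^l\big(\tilde g-dx^2-e(t)\big)\big|\le C_{j,l}\,(|x|+\rho).
\end{equation}
Hence on $\{r\le r_0\}$ the family $\tilde g$ is controlled at scale $\rho$, and $\rho^{j+2l}|\nabla^j\partial_t^l\cE|\le C_{j,l}\rho^{-1}$. On $\{r\ge r_0\}$ it is smooth up to $t=0$. For isolated singularities $\cE$ vanishes on $\{r\le r_0\}$ and at $t=0$.

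We will solve the Ricci--DeTurck equation
\begin{equation}\label{RD}
\partial_t\hat g=-2\Ric(\hat g)+L_W\hat g,\qquad W^l=\hat g^{ij}\big(\Gamma(\hat g)-\Gamma(\tilde g)\big)^l_{ij}.
\end{equation}
If $\partial_t\Phi_t=-W\circ\Phi_t$, then $\Phi_t^*\hat g(t)$ is a Ricci flow. From now on $\nabla$, $\Rm$, $\cL$ and all norms refer to $\tilde g$ or to the model. By \cite{Sh}, equation \eqref{RD} for $\hat g=\tilde g+h$ reads
\begin{equation}\label{heq}
\cL h=Q(h)-\cE,\qquad Q(h)=h\star\nabla^2h+\nabla h\star\nabla h+\Rm\star h\star h,
\end{equation}
where $\star$ denotes contractions whose coefficients are smooth functions of $h$.

\section{Linearized Ricci flow near conical singularities}\label{sec3}

\subsection{Nonhomogeneous problem}
Define a scale $\ell$ and a weight $w$ by
\[
\begin{array}{lll}
\ell=t^{1/2},& w=m(t)\,(t/\rho^2)^\mu&\text{in the expanding case},\\[2pt]
\ell=\rho,& w=\rho^{2\gamma}&\text{in the shrinking case}.
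\end{array}
\]
Here $\mu,\gamma>0$, and the function $m>0$ is specified below. For $z=(y,t)$ let $\Omega_z=B(y,c\ell)\times([t-c^2\ell^2,t]\cap I)$, and let $|u|_{j+\alpha,z}$ be the parabolic $C^{j+\alpha}$ norm of $u$ on $\Omega_z$ after rescaling by $\ell(z)^{-2}$. The Banach spaces $X_T$, $Y_T$ are given by
\[
\|u\|_{X_T}=\sup_zw^{-1}|u|_{2+\alpha,z},\qquad\|f\|_{Y_T}=\sup_z\ell^2w^{-1}|f|_{\alpha,z}.
\]
We also write $\|u\|_\flat=\sup_z|u|_{2+\alpha,z}$, and use the same notation on the model.

For $T\le T_*$ the family $\tilde g$ is controlled at scale $\ell$. In the expanding case the bounds do not depend on $g_*$, because $g_*$ is almost flat at scale $t^{1/2}$ on $\{r\ge r_0\}$. \emph{In the shrinking case we allow all constants to depend on $g_*$.} The local Schauder estimates \cite{LSU} give
\begin{equation}\label{sch}
\|u\|_{X_T}\le C\big(\sup w^{-1}|u|+\|\cL u\|_{Y_T}\big).
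\end{equation}
In the shrinking case one adds on the right the weighted $C^{2,\alpha}$ norm of $u(-T)$. Also, when $\|h\|_\flat,\|h'\|_\flat\le c$, formula \eqref{heq} gives
\begin{equation}\label{quad}
\|Q(h)-Q(h')\|_{Y_T}\le C_2\big(\|h\|_\flat+\|h'\|_\flat\big)\|h-h'\|_{X_T}.
\end{equation}

\begin{thm}\label{linear}
\begin{enumerate}
\item[i)] In the expanding case, for each $\mu>0$ there is $\gamma_0>0$ with the following property. Suppose that $m(t)=t^\gamma$ with $0<\gamma\le\gamma_0$, or else that the expanders are nondegenerate, $m$ is nondecreasing and $t^{-\gamma_0}m$ is nonincreasing. Then for $T\le T_*$ there is a linear map $\cG:Y_T\to X_T$ with
\[
\cL\cG f=f,\qquad\|\cG f\|_{X_T}\le C_1\|f\|_{Y_T}.
\]
The constant $C_1$ is independent of $T$ and of the reference metric. Under the second alternative it is also independent of $m$.
\item[ii)] In the shrinking case there is $\gamma\in(0,\frac12)$ for which such a map exists, with $C_1$ independent of $T\le T_*$.
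\end{enumerate}
\end{thm}

We prove this in the next three subsections.

\subsection{A damped equation}
For constants $A,\Lambda$ let $V=A|t|^{-1}\chi\big(\rho^2/(\Lambda|t|)\big)$. It is supported in the \emph{core} $\{\rho^2\le2\Lambda|t|\}$. If $(\cL+V)u=f$, then Kato's inequality gives, in the weak sense,
\[
\cP|u|\le|f|,\qquad\cP:=\partial_t-\Delta+V-c_n(|\Rm|+|\cE|).
\]

\begin{lem}\label{barrier}
In the expanding case let $H=t^b\rho^{-2\mu}$ with $b\in\{\mu,\mu/2\}$. In the shrinking case let $H=\rho^ae^{-K|t|/\rho^2}$ with $a\in[0,2]$. One can choose $K,\Lambda,A$ so that $\cP H\ge cH/\ell^2$, both on the model and, for $T\le T_*$, on $M$.
\end{lem}

\begin{proof}
Take $\Lambda>4$, so that $\partial_t\rho=0$ where $\rho^2\ge\Lambda|t|$. We consider this region first, and discard the term $VH\geq0$.

In the expanding case $\partial_tH=bH/t$. By \eqref{rho}, the remaining terms are bounded by $(C\rho^{-2}+C_*)H$, where $C_*=0$ on the model. This is at most $bH/(2t)$ if $\Lambda$ is large and $T$ is small.

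In the shrinking case take $\Lambda\ge K$. Then $\partial_tH=K\rho^{-2}H$. Since $K|t|\le\rho^2$, the remaining terms are bounded by $C\rho^{-2}H$ with $C$ independent of $K$. Take $K=C+1$.

Where $\rho^2\le\Lambda|t|$ we have $V=A/|t|$, and all other terms are bounded by a fixed multiple of $H/|t|$. Take $A$ large.
\end{proof}

We fix this $V$. Estimate \eqref{sch} holds for $\cL+V$ as well.

\begin{lem}\label{damped}
For $f\in Y_T$ there is a solution $u^0$ of $(\cL+V)u^0=f$ on $M\times I$, linear in $f$, with $\|u^0\|_{X_T}\le C\|f\|_{Y_T}$.
\end{lem}

\begin{proof}
In the shrinking case solve with $u^0(-T)=0$, and apply Lemma \ref{barrier} with $a=2\gamma$ and then \eqref{sch}.

In the expanding case solve on $[s,T]$ with zero data at time $s$. Since $m$ is nondecreasing, a multiple of $m(t_1)t^\mu\rho^{-2\mu}$ is a barrier on $[s,t_1]$ for each $t_1$. This gives $|u^0|\le C\|f\|_{Y_T}w$. Let $s\to0$ and use the Schauder estimates. The difference of two solutions in $X_T$ is $o(t^{\mu/2}\rho^{-2\mu})$ as $t\to0$, so it vanishes by Lemma \ref{barrier}. Hence $u^0$ is linear in $f$.
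\end{proof}

\subsection{The equation on the soliton}
On a compact time interval not containing $0$, the model has bounded geometry, and $e^{Ct}\rho^a$ is a barrier for any given $a\in\bR$. So for tensors of polynomial growth the Cauchy problem is uniquely solvable, the maximum principle holds, and each bound $O(\rho^a)$ is preserved.

Consider symmetric $2$-tensors on $\bR^k\times N$ that do not depend on $x$. We regard them as sections over $N$. Let $E$ be the closure of the smooth compactly supported sections in the norm $\sup|v|/H(\cdot,\pm1)$, where $b=\mu/2$ in the expanding case and $a=2$ in the shrinking case. The dilations, which we let act on $\bR^k$ too, identify tensors at any time $t$ with tensors at time $\pm1$ by
\begin{equation}\label{resc}
u(t)\longmapsto|t|^{-1}D^*_{|t|^{1/2}}u(t).
\end{equation}
This preserves pointwise norms. Define the \emph{period map} $S:E\to E$ by solving $\cL u=0$ from time $1$ to time $2$, or from $-1$ to $-\frac12$, and then applying \eqref{resc}.

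\begin{lem}\label{period}
The essential spectral radius of $S$ is at most $2^{-\mu/2}$ in the expanding case, and at most $\frac12$ in the shrinking case. For a nondegenerate expander, $S$ has no eigenvalue of modulus one.
\end{lem}

\begin{proof}
Let $S_0$ be the period map of $\cL+V$. Under $(y,t)\mapsto(D_\lambda y,\lambda^2t)$ the barrier $H$ is homogeneous of degree $-\mu$, resp.\ $2$. So Lemma \ref{barrier} gives $\|S_0\|\le2^{-\mu/2}$, resp.\ $\|S_0\|\le\frac12$. The difference of the undamped and the damped solution has zero initial value. It solves $\cL u=f$ with $f$ bounded and supported in a fixed compact set. Thus $S-S_0$ maps the unit ball to a set which is bounded in $C^1_{\rm loc}$ and decays uniformly faster than any power of $\rho$. Hence $S-S_0$ is compact.

An eigenvector of modulus one generates a complex solution on $N\times(0,\infty)$ with $|u|\le C(t/\rho^2)^\mu$. The equation decouples according to the splitting $\bR^k\oplus TN$. The $TN$--$TN$ part vanishes by nondegeneracy. The other parts satisfy $(\partial_t-\Delta)|u|^2\le0$, and $\max_N|u|$ is the same at times $1$ and $2$. By the strong maximum principle $|u|$ is constant, hence zero.
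\end{proof}

Outside any circle larger than the essential spectral radius, the spectrum of $S$ consists of finitely many eigenvalues of finite multiplicity. We now choose the exponents, simultaneously for all the solitons.

In the expanding case take $\gamma_0>0$ so that no eigenvalue has modulus in $(1,2^{\gamma_0}]$. Put $\gamma_-=\gamma_+=\gamma$ if $m=t^\gamma$, and $\gamma_-=0$, $\gamma_+=\gamma_0$ under the second alternative. Let $t_j=2^jT$ for $j\le0$.

In the shrinking case take $\gamma\in(0,\frac12)$ so that no eigenvalue has modulus $2^{-\gamma}$. Put $\gamma_\pm=-\gamma$, $m(t)=|t|^\gamma$, and $t_j=-2^{-j}T$ for $j\ge0$.

In all cases the spectrum avoids the annulus $2^{\gamma_-}\le|\nu|\le2^{\gamma_+}$, and
\begin{equation}\label{mgrow}
2^{\gamma_-(j-i)}\le m(t_j)/m(t_i)\le2^{\gamma_+(j-i)}\qquad(i\le j).
\end{equation}
Let $\Pi$ be the Riesz projection onto the part of the spectrum outside this annulus. It has finite rank, $S$ is invertible on its range, and for some $\kappa>0$ and all $l\ge0$,
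\begin{equation}\label{dich}
\|S^l(1-\Pi)\|\le C2^{(\gamma_--\kappa)l},\qquad\|S^{-l}\Pi\|\le C2^{-(\gamma_++\kappa)l}.
\end{equation}

\begin{prop}\label{model}
Let $f\in Y_T$ be a tensor on the model supported in the core. There is a solution of $\cL u=f$, linear in $f$, with $\|u\|_{X_T}\le C\|f\|_{Y_T}$, where $C$ is independent of $T$. In the shrinking case, moreover, $|u|\le CT^\gamma\|f\|_{Y_T}$ and $u(-T)$ is supported in $\{r\le CT^{1/2}\}$.
\end{prop}

\begin{proof}
Assume $\|f\|_{Y_T}=1$, so that $|f|\le Cm(t)/|t|$. Restricting to the slices $\{x\}\times N$ and applying \eqref{resc}, we regard $u(t_j)$ as a bounded continuous function $v_j:\bR^k\to E$. Since the model is a product, the homogeneous equation acts from time $t_i$ to time $t_j$ by
\[
U_{j,i}=S^{j-i}e^{(t_j-t_i)\Delta_x}.
\]
Let $b_j$ be the value at $t_j$ of the solution of $\cL u=f$ with zero data at $t_{j-1}$. By scaling, $\|b_j\|\le Cm(t_j)$. We look for a sequence with
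\begin{equation}\label{rec}
v_j=U_{j,j-1}v_{j-1}+b_j,\qquad\|v_j\|\le Cm(t_j).
\end{equation}
Solving the Cauchy problem from each $v_j$ then gives a solution on all of $I$, with
\begin{equation}\label{first}
|u|\le Cm(t)(t/\rho^2)^\mu,\qquad\text{resp.}\qquad|u|\le C|t|^{\gamma-1}\rho^2.
\end{equation}

\emph{Expanding case.} Let $\chi_i$ be the Fourier multiplier $\chi(t_i|\xi|^2)$ on $\bR^k$, with $\chi_i=1$ if $k=0$. Set
\[
v_j=\sum_{i\le j}U_{j,i}(1-\Pi\chi_i)b_i-\sum_{j<i\le0}U_{j,i}\Pi\chi_ib_i.
\]
In the second sum the backward heat operator acts only on bounded frequencies. After scaling, its symbol is $\chi(|\xi|^2)e^{\sigma|\xi|^2}$ with $0<\sigma<1$, whose kernel is uniformly bounded in $L^1$. So by \eqref{dich},
\[
\|U_{j,i}\Pi\chi_i\|\le C2^{-(\gamma_++\kappa)(i-j)}\qquad(j<i).
\]
In the first sum write $1-\Pi\chi_i=(1-\Pi)+\Pi(1-\chi_i)$. For $i<j$, the scaled symbol of $e^{(t_j-t_i)\Delta_x}(1-\chi_i)$ is $(1-\chi(|\xi|^2))e^{-\sigma|\xi|^2}$ with $\sigma=2^{j-i}-1\ge1$. It is supported in $|\xi|\ge1$, so its kernel has $L^1$ norm at most $Ce^{-\sigma/2}$. This decay beats the growth of $\|S^{j-i}\|$. Together with \eqref{dich} we get
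\[
\|U_{j,i}(1-\Pi\chi_i)\|\le C2^{(\gamma_--\kappa)(j-i)}\qquad(i\le j).
\]
By \eqref{mgrow} both sums converge and are bounded by $Cm(t_j)$. The recursion in \eqref{rec} follows by subtraction. Now \eqref{first} and \eqref{sch} finish this case.

\emph{Shrinking case.} Here $k=0$. Smooth compactly supported sections are dense in $E$ and $\Pi$ has finite rank. So there is a linear map $\iota$ from the range of $\Pi$ to such sections with $\Pi\iota={\rm id}$. Put $v_0=-\iota\sum_{i\ge1}S^{-i}\Pi b_i$ and define $v_j$ by the recursion. Then
\[
v_j=S^j(1-\Pi)v_0+\sum_{1\le i\le j}S^{j-i}(1-\Pi)b_i-\sum_{i>j}S^{j-i}\Pi b_i,
\]
and \eqref{rec} follows from \eqref{mgrow} and \eqref{dich}. The tensor $u(-T)$ is supported in $\{r\le CT^{1/2}\}$, and its rescaled $C^{2,\alpha}$ norm is at most $CT^\gamma$. By \eqref{first}, the tensor $(\cL+V)u=f+Vu$ is bounded by $C|t|^{\gamma-1}$, and it is supported in the core. Lemma \ref{barrier} with $a=2\gamma$ and with $a=0$ therefore gives
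\[
|u|\le C\min\{\rho^{2\gamma},T^\gamma\}.
\]
We conclude by \eqref{sch}.
\end{proof}

\subsection{Uniform estimate when $T$ is small}

\begin{proof}[Proof of Theorem \ref{linear}]
Given $f\in Y_T$, take $u^0$ from Lemma \ref{damped}. Then $\cL u^0=f-Vu^0$, and $Vu^0$ is supported in the core.

Fix a small $r_1\le r_0/4$. Cover each $B$ by balls of radius $r_1$ whose doubles have overlap bounded in terms of $k$, and let $\{\phi_a\}$ be a subordinate partition of unity. In the coordinates of \eqref{close} about the center of the $a$-th ball, put $\psi_a=\chi(|x|/r_1)\chi(r/r_1)$. For $T$ small, $\psi_a=1$ on the support of $\phi_aVu^0$. Let $u_a$ be the solution on the model which Proposition \ref{model} gives for the right hand side $\phi_aVu^0$, and set
\[
\cG_0f=u^0+\sum_a\psi_au_a.
\]
For $T$ small, $\|\cG_0\|\le C$ with $C$ independent of $r_1$. If $\cL_a$ denotes the operator of the model in the $a$-th chart, then
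\[
\cL\cG_0f-f=\sum_a\psi_a(\cL-\cL_a)u_a+\sum_a[\cL,\psi_a]u_a.
\]

In the expanding case, \eqref{close} bounds the first sum in $Y_T$ by $Cr_1\|f\|_{Y_T}$. Each term of the second sum contains a derivative of $\psi_a$, so that sum is bounded by $CT^{1/2}r_1^{-1}\|f\|_{Y_T}$. We choose first $r_1$ and then $T$ small.

In the shrinking case the first sum vanishes. Near the support of $\nabla\psi_a$ the tensor $u_a$ solves the homogeneous equation, vanishes at $t=-T$, and is bounded by $CT^\gamma\|f\|_{Y_T}$. By the local Schauder estimate the second sum is bounded by $C_*T^\gamma\|f\|_{Y_T}$.

In both cases $\|\cL\cG_0-{\rm id}\|\le\frac12$ for $T\le T_*$, and we take $\cG=\cG_0(\cL\cG_0)^{-1}$.
\end{proof}

\section{Short time existence of the Ricci flow}\label{sec4}

In this section we are in the expanding case, and $\mu=\beta/4$.

\begin{thm}\label{exist}
Under the assumptions of Theorem \ref{main}, there are a reference metric, a weight with $m(0^+)=0$, and $T>0$ such that \eqref{RD} has a smooth solution
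\[
\hat g=\tilde g+\bar h+u\quad\text{on }M\times(0,T],\qquad u\in X_T.
\]
Here $\bar h$ is the smoothing of $h_0=g_0-g_*$ given by Lemma \ref{moll}.
\end{thm}

By \eqref{heq}, the equation for $u$ is
\begin{equation}\label{ueq}
\cL u=F+Q(\bar h+u)-Q(\bar h),\qquad F:=Q(\bar h)-\cE-\cL\bar h.
\end{equation}

\begin{lem}\label{moll}
Suppose $|h_0|_{g_*}\le\delta$, with $\delta$ small. There are a smooth tensor $\bar h$ on $M\times(0,T_*]$ and a positive bounded nondecreasing function $\varpi$ with $\varpi(0^+)=0$ such that
\begin{gather}
|\bar h|\le\varpi(\rho),\qquad t^{\frac j2+l}|\nabla^j\partial_t^l\bar h|\le\varpi(\rho)(t/\rho^2)^{\beta/2}\quad(1\le j+2l\le4),\label{hbar}\\
t|F|_{\alpha,z}\le\varpi(\rho)(t/\rho^2)^{\beta/2},\qquad\|\bar h\|_\flat\le C_3\delta+o(1).\label{resid}
\end{gather}
The constant $C_3$ is independent of $g_*$. On compact subsets of $Z^\circ$ we have $\bar h-h_0=O(t^{\beta/2})$. If the rate is H\"older, then $\varpi(s)\le C_*s^\theta$.
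\end{lem}

We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem \ref{exist}]
Take $\gamma_0$ from Theorem \ref{linear}. In case i) let $m=t^\gamma$ with $\gamma=\min\{\gamma_0,\theta/2,\beta/4\}$. In case ii) the function $m$ will be chosen below, and $C_1$ does not depend on it. Since $C_1,C_2,C_3$ are independent of the reference metric, we may first fix $\delta$ so small that $C_3\delta<c/2$ in \eqref{quad} and $8C_1C_2C_3\delta<1$. Then we choose $g_*$ with $|g_0-g_*|_{g_*}\le\delta$.

Let $m_0(t)=\sup_M\varpi(\rho)(t/\rho^2)^{\beta/4}$. Splitting at $\rho=t^{1/4}$ shows that $m_0(0^+)=0$. In case i) we have $m_0\le C_*t^\gamma$. In case ii) put
\[
m(t)=\sup_{0<s\le T_*}m_0(s)\min\{1,(t/s)^{\gamma_0}\}.
\]
This function satisfies the conditions of Theorem \ref{linear}, $m\ge m_0$ and $m(0^+)=0$. In both cases \eqref{resid} gives $\|F\|_{Y_T}\le C_*$, uniformly in $T\le T_*$.

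On the ball $\|u\|_{X_T}\le2C_1C_*$ we have $\|u\|_\flat\le2C_1C_*m(T)=o(1)$. By \eqref{quad}, the map
\[
u\longmapsto\cG\big(F+Q(\bar h+u)-Q(\bar h)\big)
\]
has Lipschitz constant at most $2C_1C_2C_3\delta+o(1)$ on this ball. This is less than $\frac12$ for $T$ small. The map sends $0$ to a point of norm at most $C_1C_*$, so it is a contraction of the ball. Its fixed point solves \eqref{ueq}. By interior parabolic regularity $\hat g$ is smooth for $t>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{moll}]
Cover $Z^\circ$ by charts of bounded overlap which, near the singular set, have size comparable to $r$ and are uniformly controlled after rescaling. Take a partition of unity adapted to them. In each chart convolve the components of $h_0$ with a mollifier of radius $t^{1/2}$, and patch the results with the partition of unity. This makes sense where $r\ge Lt^{1/2}$, for a large constant $L$. Multiply by $1-\chi(r/(Lt^{1/2}))$ and extend by zero to obtain $\bar h$.

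For small $s$ put $\varpi(s)=C_*\big(s+\sup_{s'\le C_*s}\omega(s')\big)$, and let $\varpi$ be a large constant for other $s$. A derivative of the mollifier has integral zero, which gains the factor $(t/\rho^2)^{\beta/2}$ from the H\"older continuity of $h_0$. A derivative of the partition of unity, or a Christoffel symbol, gains $t^{1/2}/\rho$. Where the cutoff is not constant, $\rho^2$ is comparable to $t$. This proves \eqref{hbar}, and the convergence to $h_0$ is clear.

Every term of $F$ is $\cE$, or contains a derivative of $\bar h$, or contains $\Rm\star\bar h$. Since $t|\cE|_{\alpha,z}\le C_*t/\rho$ and $t|\Rm|_{\alpha,z}\le C_*t/\rho^2$, the first bound in \eqref{resid} follows after enlarging $\varpi$.

Finally, the bound for the derivatives in \eqref{hbar} tends to zero uniformly as $t\to0$. The tensor $\bar h$ is small where $\rho$ is small, and converges uniformly to $h_0$ elsewhere. So $\sup|\bar h|\le\delta+o(1)$, which gives the second bound.
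\end{proof}

\section{Smoothness and nonuniqueness across $t=0$}\label{sec5}

Let $\Phi_t$ be the flow of $-W$ with $\Phi_T={\rm id}$, and let $g(t)=\Phi_t^*\hat g(t)$.

\begin{thm}\label{smooth}
The Ricci flow $g(t)$ has properties a), b) and c) of Theorem \ref{main}. Moreover, $t|\Rm(\hat g)|\to0$ along any sequence with $t\to0$ and $r/t^{1/2}\to\infty$.
\end{thm}

\begin{proof}
Put $h=\bar h+u$. By Section \ref{sec4},
\begin{equation}\label{small}
|h|_{2+\alpha,z}\le C_*\big(\varpi(2\rho)+m(t)\big),\qquad\sup_M\big(t^{1/2}|\nabla h|+t|\nabla^2h|\big)\to0\quad(t\to0).
\end{equation}
The second statement and $|\Rm(\tilde g)|\le C_*\rho^{-2}$ give both curvature assertions. On the regions $r\le Lt^{1/2}$, for any fixed $L$, the first statement and \eqref{close} show that the rescalings of $\hat g$ converge to the model in $C^{2+\alpha}_{\rm loc}$. By interior estimates the convergence is smooth, and the rescaled vector fields $W$ tend to zero. This proves c). Also $\hat g(t)\to g_0$ locally uniformly on $Z^\circ$, which is the first part of b).

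On $\{r\le s\}$, up to a factor which tends to $1$ as $s,t\to0$, the metric $\hat g(t)$ is a Riemannian submersion over $B$ with fibers of diameter $O(s+t^{1/2})$. Let $t\ll s^4$. A curve of bounded length makes $O(1/s)$ excursions from $\{r\ge s\}$ to $\{r\le s^2\}$. In each of them, replace the part between the first and the last visit to $\{r\le s^2\}$ by a horizontal curve in $\{r=s^2\}$ followed by a curve in one fiber. Apart from the factor above, this costs $O(s^2)$ each time. So distances can be computed, up to a small error, in $\{r\ge s^2\}$, where $\hat g(t)\to g_0$ uniformly. The same applies to $g_0$, and a) follows.

Now let $g_0$ be smooth on $Z^\circ$. Let $\hat g_j(t)$ be the Taylor polynomial of degree $j$ of the formal solution of \eqref{RD} with initial value $g_0$. Suppose that $|\hat g-\hat g_j|_{2+\alpha,z}=O(t^\sigma)$ near a compact subset of $Z^\circ$; this is true for $\sigma=\mu$. Multiply $\hat g-\hat g_j$ by a fixed cutoff function and call the result $v$. Subtracting the two equations gives
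\[
\big|\partial_tv-\hat g_j^{ab}\nabla_a\nabla_bv\big|_{\alpha,z}=O\big(t^{2\sigma-1}+t^{\sigma-\frac12}+t^j\big).
\]
The maximum principle and the Schauder estimate improve $\sigma$ to $\min\{2\sigma,\sigma+\frac12,j+1\}$ on a smaller set. After finitely many steps $\sigma=j+1$. Since $j$ is arbitrary, interior estimates at scale $t^{1/2}$ show that $\hat g$, and hence $W$, is smooth on $Z^\circ\times[0,T]$.

The integral curve of $-W$ starting from $(y,0)$, $y\in Z^\circ$, therefore exists for a short time, and then up to time $T$ because $M$ is closed. Let $\Psi(y)$ be its endpoint. Then $\Psi$ is an open embedding, and $\Phi_t\circ\Psi$ extends smoothly to $t=0$ as the identity. Hence $\Psi^*g(t)=(\Phi_t\circ\Psi)^*\hat g(t)$ extends smoothly with value $g_0$.
\end{proof}

Next we turn to flows that run into a singularity. The existence of closed flows modelled on a given shrinker is due to Stolarski \cite{St}. We include a proof because we need a rate for the final metric.

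\begin{thm}\label{shrink}
Let $g_*$ be a reference metric with isolated singularities, and choose a shrinker for each cone. There is a smooth Ricci flow on $M\times[-T,0)$ with $|t||\Rm|$ bounded, whose blow-ups at the singular points are the given shrinkers. As $t\to0$ it converges, in the sense of a) and b), to a conical space $(Z,g_0)$ with the same cones, a H\"older rate, and $g_0$ smooth on $Z^\circ$.
\end{thm}

\begin{proof}
The error $\cE$ is smooth, supported in $\{r\ge r_0\}$, and zero at $t=0$. So $\|\cE\|_{Y_T}\le C_*T^{1-\alpha/2}$. Also $\|u\|_\flat\le C_*\|u\|_{X_T}$. By Theorem \ref{linear} and \eqref{quad}, the map $u\mapsto\cG(Q(u)-\cE)$ is a contraction of the ball of radius $2C_1\|\cE\|_{Y_T}$ when $T$ is small. Its fixed point gives a solution $\hat g=\tilde g+u$ of \eqref{RD} with
\[
|u|_{2+\alpha,z}\le o(1)\,\rho^{2\gamma}
\]
at scale $\rho$. Thus $|\Rm(\hat g)|\le C_*\rho^{-2}$, and the blow-ups are the given shrinkers.

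On compact subsets of $Z^\circ$ the bound is uniform up to $t=0$. By interior regularity, $\hat g$ is smooth for $-T<t<0$ and extends smoothly to $Z^\circ\times\{0\}$. The final metric $g_0=g_*+u(0)$ satisfies $\omega(s)\le C_*s^{2\gamma}$. The passage to a Ricci flow, the embedding $\Psi$ and the Gromov--Hausdorff convergence are obtained as in Theorem \ref{smooth}, with time reversed. Finally we replace $T$ by $T/2$.
\end{proof}

By Theorem \ref{main} i), this flow can be continued with any expanders asymptotic to the same cones. The pullbacks of the two flows to $Z^\circ$ join smoothly, since $g_0$ determines all their time derivatives at $t=0$.

\begin{proof}[Proof of Theorem \ref{nonunique}]
We use the main theorem of \cite{AK}. For the given $p,q,J$ there is a cone $\cC$ over $\Sigma=\bS^p\times\bS^q$ which is the asymptotic cone of
\begin{enumerate}
\item[i)] a shrinker on $\bS^p\times\bR^{q+1}$,
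\item[ii)] pairwise nonisometric expanders $N_1,\dots,N_J$ on $\bS^p\times\bR^{q+1}$, and
\item[iii)] an expander $N'$ on $\bR^{p+1}\times\bS^q$.
\end{enumerate}
All of them are doubly warped products over $\Sigma$. None is flat, since $p,q\geq2$.

Let $Z^\circ=(0,4)\times\Sigma$ and $g_*=ds^2+\varphi(s)^2g_\Sigma$, where $\varphi>0$ is smooth, $\varphi=s$ on $(0,1]$ and $\varphi=4-s$ on $[3,4)$. Placing the shrinker at both ends, Theorem \ref{shrink} gives a Type I flow on $\bS^p\times\bS^{q+1}$ which converges to a conical space $(Z,g_0)$ with two singular points and a H\"older rate.

Now apply Theorem \ref{main} i) to $(Z,g_0)$. With $N_i$ at both ends we obtain a continuation on $\bS^p\times\bS^{q+1}$. With $N_i$ at one end and $N'$ at the other we obtain a continuation on
\[
(\bS^p\times D^{q+1})\cup(D^{p+1}\times\bS^q)=\bS^{p+q+1}.
\]
By Theorem \ref{smooth}, the nonflat pointed limits of $(M,t^{-1}g(t))$ as $t\to0$ are exactly the chosen expanders. These sets of limits are $\{N_i\}$ in the first family and $\{N_i,N'\}$ in the second. In each family they are different for different $i$, so the continuations are pairwise nonisometric.

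This covers the dimensions $5\le n\le9$. For $n\ge10$, take the product of the example with $p=q=2$ and a flat torus $\mathbb T^{n-5}$. Its continuations live on $\bS^2\times\bS^3\times\mathbb T^{n-5}$ and on $\bS^5\times\mathbb T^{n-5}$, which have different second homotopy groups.
\end{proof}

\end{document}
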